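# Vanishing viscosity and the Lax–Oleinik formula on networks of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vanishing viscosity method converges for coercive Hamilton–Jacobi equations on networks of any dimension, with junctions of any codimension, without convexity. This includes Hamiltonians on $\mathbb R^n$ that are discontinuous along a locally polyhedral stratification. For convex Hamiltonians we identify the flux limiter selected on each stratum and prove a Lax–Oleinik formula. The same method gives homogenization of nonconvex and viscous equations in periodic media with defects. The main tool is a contact theorem that involves no equation.

## 1. Introduction

### 1.1 The problem and what was known

Do the solutions of
$$u^\varepsilon_t+H(x,Du^\varepsilon)=\varepsilon\Delta u^\varepsilon\quad\text{in }(0,\infty)\times X,\qquad u^\varepsilon(0,\cdot)=u_0, \tag{1.1}$$
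converge as $\varepsilon\to0$, when $X$ consists of cells carrying unrelated Hamiltonians?

**Codimension one.** For graphs, and for half-spaces glued along a hyperplane, the answer is yes. Imbert and Monneau [IM] described junction conditions for quasiconvex Hamiltonians by flux limiters. The viscous limit was studied in [CMS] and identified in [IN, BBCI]. Lions and Souganidis [LS] proved convergence without convexity; see also [Mo, FIM]. Pozza and Siconolfi [PS] proved the Lax–Oleinik formula on general one-dimensional networks, and Pozza [Po] treated the nonautonomous case.

**Higher codimension.** Bressan and Hong [BH] and Barles and Chasseigne [BC] developed a theory for convex problems in which a Hamiltonian is *prescribed* on every stratum. Uniqueness is also known for special structures [CH]. To my knowledge no general convergence theorem for (1.1) was known, even for three convex Hamiltonians on three sectors of the plane.

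In probability, large deviations are known for drifts that jump across a hyperplane [BDE]. They are known in all codimensions for lattice queueing models [DE, Ig], by arguments that rely on the linear Markov structure.

**Defects.** Achdou and Le Bris [AL1, AL2], following lectures of Lions on joint work with Souganidis, homogenized convex first-order equations with point and line defects. They note in [AL1] that the viscous case seems more challenging.

The usual route to convergence is a comparison principle for the formal limit problem. In codimension two this principle is false. On $\mathbb R^2$ let $H(x,p)=|p-\operatorname{sgn}x|$, with the sign taken coordinatewise. For every $k\in[0,\sqrt2]$, the function
$$|x_1|+|x_2|-k(t-|x|)_+$$
is a solution in Ishii's sense and satisfies the Kirchhoff condition of [LS] on the four open half-axes. All these solutions have the same initial datum.

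### 1.2 Setting

A *fan* is a finite family of $n$-dimensional closed convex polyhedral cones $K_i\subset\mathbb R^N$, any two of which meet in a common face. We require that any two cones containing a point $y$ be joined by a chain of cones containing $y$, in which consecutive cones share an $(n-1)$-face. We write $K=\bigcup K_i$.

A *chart* of $X\subset\mathbb R^N$ at $x$ is a local $C^1$ diffeomorphism $\Psi$ of $\mathbb R^N$, with $\Psi(x)=0$ and $D\Psi(x)=\mathrm{Id}$, that maps $X$ locally onto such a $K$. Its *cells* are the sets $\Psi^{-1}(K_i)$.

An *$n$-dimensional network* is a connected set $X$ with a chart at every point, which is either compact or the union of a fan. Examples are finite graphs, $\mathbb R^n$, closed manifolds, convex polytopes, and surfaces with soap-film singularities.

We equip $X$ with $n$-dimensional Hausdorff measure. The operator $\Delta$ is that of the form $\int_X|Du|^2$, closed from the compactly supported Lipschitz functions. It encodes Kirchhoff's condition along the $(n-1)$-faces. Equation (1.1) is understood weakly.

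The Hamiltonian is defined for a.e. $x\in X$ and all $p$ tangent to $X$ at $x$. We assume the following, for some $\Lambda\ge1$.

* **(H1)** $|H(x,p)-H(x,p')|\le\Lambda|p-p'|$, $\;H(x,0)\le\Lambda$, and $H(x,p)\ge|p|/\Lambda-\Lambda$.
* **(H2)** Every point has a chart on each of whose closed cells $H$ agrees a.e. with a continuous function $H_i(x,p)$.

We only use charts as in (H2). The *tangent problem* at $x$ is the network $K^x=K$ with $H^x(y,p)=H_i(x,p)$ for $y\in K_i$. It does not depend on the chart, and it satisfies (H1) and (H2).

A *blow-up* of a Lipschitz function $u$ at $(t,x)$, $t>0$, is a locally uniform limit on $\mathbb R\times K^x$, along a sequence $h\to0^+$, of
$$h^{-1}\big[u(t+hs,\Psi^{-1}(hy))-u(t,x)\big].$$

### 1.3 Results

**Theorem A.** *Assume (H1) and (H2), and let $u_0$ be Lipschitz.*

1. *As $\varepsilon\to0$, $u^\varepsilon$ converges locally uniformly to a Lipschitz function $u(t,\cdot)=S_tu_0$.*
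2. *$(S_t)$ is a semigroup and, with $c=(2+\Lambda)^2/4$,*
$$S_tf(x)-S_tg(x)\le\max_{y\in X,\ |y-x|\le ct}(f-g)(y). \tag{1.2}$$
3. *Let $S^x$ be the semigroup of the tangent problem at $x$. Then $u$ is the only Lipschitz function with initial value $u_0$ all of whose blow-ups $U$, at all points $(t,x)$, satisfy $U(s+\tau)=S^x_\tau U(s)$ for $s\in\mathbb R$ and $\tau\ge0$.*

Thus the junction condition at $x$ depends only on the tangent problem. Part 3 is modelled on Bressan's characterization of solutions of conservation laws [Br].

In the convex case the condition is explicit. Let $E_x$ be the largest linear space of translations preserving $(K^x,H^x)$. It plays the role of the tangent space to the stratum through $x$. Call $w\in H^1_{\rm loc}(K^x)$ *admissible* if it is $E_x$-invariant and
$$|w(y)-w(y')|\le C(|y-y'|+|y-y'|^\alpha)$$
for some $C$ and some $\alpha\in(0,1]$. For $p,q\in E_x$ define the flux limiter and the Lagrangian by
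$$A_x(p)=\inf\{\lambda:\ -\Delta w+H^x(y,p+Dw)\le\lambda\text{ on }K^x\text{ for some admissible }w\},$$
$$\mathcal L(x,q)=\sup_{p\in E_x}\,\big(p\cdot q-A_x(p)\big).$$
Set $\mathcal L(x,q)=+\infty$ for $q\notin E_x$.

**Theorem B.** *If in addition $H$ is convex in $p$, then*
$$S_tu_0(x)=\min\Big\{u_0(\xi(0))+\int_0^t\mathcal L(\xi,\dot\xi)\,ds\Big\},$$
*the minimum being over absolutely continuous $\xi:[0,t]\to X$ with $\xi(t)=x$. It is attained by a $c$-Lipschitz curve.*

For $n=1$ this is the formula of [PS], with vertex constants $c_x=-A_x(0)$.

Every codimension can contribute a new flux limiter. Take $H=|p+\operatorname{sgn}x|$ on $\mathbb R^n$. At a point where $m$ coordinates vanish, and with $\operatorname{sgn}0=0$,
$$A_x(p)=A:=(m+|p+\operatorname{sgn}x|^2)^{1/2}.$$
The choice $w=0$ gives "$\le$". For "$\ge$", let $y'$ denote those $m$ coordinates, use $H^x(y,p+Dw)\ge A+A^{-1}\operatorname{sgn}y'\cdot Dw$, and test with $e^{-|y'|_1/A}$.

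On $\mathbb R^n$, quadratic growth is allowed.

**Theorem C.** *Let $X=\mathbb R^n$ and $u_0\in C_b^2$. Suppose that $H$ satisfies (H2), is locally Lipschitz in $p$ uniformly in $x$, and obeys $|p|/\Lambda-\Lambda\le H\le\Lambda(1+|p|^2)$. Then (1.1) has a Lipschitz solution whose gradient is bounded uniformly in $\varepsilon\le1$. It solves (1.1) for a fixed truncation of $H$ that satisfies (H1) and (H2) and is convex if $H$ is. In particular $u^\varepsilon$ converges.*

For example, let $dY=b(Y)\,dt+\sqrt{2\varepsilon}\,dW$, with $b$ bounded and piecewise continuous in the sense of (H2). Taking $H=|p|^2-b\cdot p$ shows that $-\varepsilon\log\mathbb E\,e^{-u_0(Y_t)/\varepsilon}$ converges.

**Theorem D.** *Let $\nu\ge0$. Let $H(y,p)$ be bounded and uniformly continuous on $\mathbb R^n\times B_M$ for every $M$, and coercive uniformly in $y$. If $\nu>0$, assume (H1). Suppose that for each $i$, each $M$ and each sign,*
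$$\lim_{R\to\infty}\sup\{|H(y\pm ke_i,p)-H(y,p)|:\ k\in\mathbb N,\ \pm y_i\ge R,\ |p|\le M\}=0. \tag{1.3}$$
*Then, for each bounded Lipschitz initial datum, the solutions of $u_t^\varepsilon+H(x/\varepsilon,Du^\varepsilon)=\nu\varepsilon\Delta u^\varepsilon$ converge locally uniformly.*

Condition (1.3) allows point defects, periodic defects along coordinate lines and half-lines, and different $\mathbb Z^n$-periodic media in different orthants.

We do not obtain rates of convergence, nor a closed formula for the junction condition in the nonconvex case.

## 2. The contact theorem

In this section $K_1,\dots,K_l\subset\mathbb R^N$ are arbitrary closed convex polyhedral cones with union $K$. Balls are closed. We fix a nonempty set $\Theta$, which will be a single point except in the proof of Theorem D.

For $\Omega\subset K$, a function $u$ on $\Omega\times\Theta$ is *$(L,\varepsilon)$-Lipschitz* if
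$$|u(x,\theta)-u(x',\theta')|\le L(|x-x'|+\varepsilon).$$
We call $\varepsilon$ its *scale*. On a compact set, a bounded sequence of such functions with scales tending to $0$ has a uniformly convergent subsequence. The limit is $L$-Lipschitz and independent of $\theta$.

Functions $u,v$ with scales $\varepsilon,\varepsilon'$ have an *$(R,\eta)$-contact* at $(a,b)\in K\times K$ if the following hold.

* **(C1)** $B_R\cap\varepsilon^{-1}(K_i-a)=B_R\cap\varepsilon'^{-1}(K_i-b)$ for all $i$.
* **(C2)** There is $\theta$ such that, for all $h\in B_R\cap\varepsilon^{-1}(K-a)$ and all $\theta'$,
$$\frac{u(a+\varepsilon h,\theta')-u(a,\theta)}{\varepsilon}\le\frac{v(b+\varepsilon'h,\theta')-v(b,\theta)}{\varepsilon'}+\eta .$$

Adding a $\gamma$-Lipschitz function of $x$ to $u$ or to $v$ changes $\eta$ by at most $\gamma R$.

**Theorem 2.1.** *Let $\Omega$ be a neighbourhood of $x_0$ in $K$. Let $u_j$ be $(L,\varepsilon_j)$-Lipschitz and $v_k$ be $(L,\varepsilon_k')$-Lipschitz on $\Omega\times\Theta$, with $\varepsilon_j,\varepsilon'_k\to0$. Suppose that $u_j\to u$ and $v_k\to v$ uniformly, and that $u-v$ has a local maximum at $x_0$.*

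*Then for all $R,\eta>0$ there are arbitrarily large $j,k$, and points $a,b$ arbitrarily close to $x_0$, such that $u_j,v_k$ have an $(R,\eta)$-contact at $(a,b)$.*

No relation between the two sequences of scales is assumed. This is what will allow us to compare different subsequential limits.

*Proof.* If $K=\{0\}$, choose $\theta$ maximizing $u_j(0,\cdot)/\varepsilon_j-v_k(0,\cdot)/\varepsilon_k'$ up to $\eta$. This settles $N=0$. We argue by induction on $N$ and assume $K\ne\{0\}$.

**Step 1: the case $x_0\neq0$.** Use orthogonal coordinates $(z,y)\in\mathbb R\times\mathbb R^{N-1}$ centred at $x_0$, with $z$ along $x_0$. Near $x_0$, each $K_i$ is either absent or equal to $\mathbb R\times K_i'$ for a polyhedral cone $K_i'$.

Put $\gamma=\eta/(6R)$. Subtract $\gamma|x-x_0|$ from $u_j$ and $u$. The maximum becomes strict, and it now suffices to find an $(R,5\gamma R)$-contact.

For small $\mu$, the function $u(z,y)-v(z',y)-(z-z')^2/(2\mu)$ has a local maximum at a point $(z_1,z_2,y_1)$ as close to the origin of these coordinates as we wish. Let $p=(z_1-z_2)/\mu$. For a small $r\le\mu\gamma/2$ set
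$$\varphi_j(y,\theta)=\sup_{|z-z_1|\le r}\big[u_j(z,y,\theta)-pz-\gamma|z-z_1|\big],$$
$$\psi_k(y,\theta)=\inf_{|z'-z_2|\le r}\big[v_k(z',y,\theta)-pz'+\gamma|z'-z_2|\big].$$
These functions satisfy the same Lipschitz conditions as $u_j$ and $v_k$. They converge uniformly to the functions $\varphi,\psi$ built in the same way from $u,v$.

On this range of $z,z'$, the quadratic penalty exceeds its linearization at $(z_1,z_2)$ by at most $\frac\gamma2(|z-z_1|+|z'-z_2|)$. Hence $\varphi-\psi$ has a local maximum at $y_1$. Moreover, the extrema defining $\varphi(y_1)$ and $\psi(y_1)$ are attained only at $z_1$ and $z_2$.

By induction, $\varphi_j,\psi_k$ have an $(R,\gamma R)$-contact at some $(a',b')$, with parameter $\theta$. Choose $z_a$ realizing $\varphi_j(a',\theta)$ up to $\gamma R\varepsilon_j$, and $z_b$ realizing $\psi_k(b',\theta)$ up to $\gamma R\varepsilon_k'$. We may take $j,k$ large and $a',b'$ near $y_1$. Then $z_a,z_b$ are near $z_1,z_2$, so small shifts of them remain in the allowed range. For $h=(h_0,h')\in B_R$ this gives
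$$u_j(z_a+\varepsilon_jh_0,a'+\varepsilon_jh',\theta')-u_j(z_a,a',\theta)\le\varphi_j(a'+\varepsilon_jh',\theta')-\varphi_j(a',\theta)+\varepsilon_j(ph_0+2\gamma R).$$
The reverse inequality holds for $v_k,\psi_k$, with last term $\varepsilon_k'(ph_0-2\gamma R)$. So $u_j,v_k$ have an $(R,5\gamma R)$-contact at $((z_a,a'),(z_b,b'))$.

**Step 2: the case $x_0=0$.** Suppose that, after discarding finitely many terms, there is no $(R,\eta)$-contact with $a,b\in B_\delta$. Take $\delta$ so small that $K\cap B_{2\delta}\subset\Omega$ and $0$ maximizes $u-v$ there. Put $\gamma=\eta/(2R)$, fix $\theta_0\in\Theta$, and write
$$w^s(y,\theta)=s^{-1}\big[w(sy,\theta)-w(0,\theta_0)\big],\qquad y\in K\cap B_1.$$
Then $u_j^s$ has scale $\varepsilon_j/s$. Since the $K_i$ are cones, contacts are preserved by rescaling. Therefore
$$u_j^s\text{ and }v_k^t\text{ have no }(R,\eta)\text{-contact, for any }j,k\text{ and any }s,t\le\delta. \tag{2.1}$$

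The curve $s\mapsto u^s$ is continuous and precompact in $C(K\cap B_1)$. Two of its points, with parameters in ratio less than $1/4$, are therefore at distance less than $\gamma/2$. So we can fix $s\le\delta$ and a nondegenerate compact interval $J\subset(0,\frac14]$ such that
$$\|u^{\rho s}-u^s\|_\infty\le\gamma/2\qquad\text{for all }\rho\in J. \tag{2.2}$$
Define
$$\Gamma(w)=\sup_{y\in K,\ |y|=1}\big[u^s(y)-w(y,\theta_0)\big].$$
We will show that $\Gamma(v_k^t)\ge\gamma/2$ for one very small $t$, and that this inequality propagates up to $t=s$.

*Claim 1 (propagation). There is $\kappa_*>0$ such that, whenever $t\le s$, $\varepsilon_k'/t\le\kappa_*$ and $\rho\in J$,*
$$\Gamma(v_k^{\rho t})\ge\gamma/2\quad\Longrightarrow\quad\Gamma(v_k^t)\ge\gamma/2 .$$

Otherwise there are counterexamples $w_m=v_{k_m}^{t_m}$ and $\rho_m$, with scales tending to $0$. Along a subsequence, $w_m\to w$ uniformly and $\rho_m\to\rho\in J$. Then $\Gamma(w)\le\gamma/2\le\Gamma(w^\rho)$.

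By (2.2) there is a unit vector $y_*\in K$ with $u^{\rho s}(y_*)\ge w^\rho(y_*)$, that is, $(u^s-w)(\rho y_*)\ge0$. Consider
$$u^s(y)-w(y)-\gamma\big||y|-\rho\big|.$$
This function is nonnegative at $\rho y_*$. It equals $-\gamma\rho$ at $0$, and it is at most $\gamma/2-3\gamma/4$ on $|y|=1$. So it has a maximum at a point with $0<|y|<1$.

Apply Step 1 at that point to the sequences $(u_j^s)_j$ and $(w_m+\gamma||y|-\rho|)_m$. We obtain an $(R,\eta/2)$-contact between them, hence an $(R,\eta)$-contact between some $u_j^s$ and some $w_m$. This contradicts (2.1).

*Claim 2 (equal scales). Let $j$ be large and $\kappa=\varepsilon_j/s$. If $t\le s$ and $\varepsilon_k'/t=\kappa$, then $\Gamma(v_k^t)\ge\gamma/2$.*

Choose $(a,\theta)$ maximizing $u_j^s-v_k^t-\gamma|y|$ on $(K\cap B_1)\times\Theta$ up to $\kappa\eta/2$. If $|a|\le1-R\kappa$, there is an $(R,\eta)$-contact at $(a,a)$, contrary to (2.1). So $|a|>1-R\kappa$.

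The function being maximized vanishes at $(0,\theta_0)$. Moving from $(a,\theta)$ to $(a/|a|,\theta_0)$ therefore gives
$$\Gamma(v_k^t)\ge\gamma-C(L,R,\eta)\,\kappa-\|u_j^s-u^s\|_\infty ,$$
which proves the claim.

*Conclusion.* Fix $j$ as in Claim 2, with $\varepsilon_j/s\le\kappa_*$. The intervals $\{\rho^m:\rho\in J\}$ overlap for large consecutive $m$, so they cover an interval $(0,c_0)$. For every large $k$ we can thus write $\varepsilon_k'/\varepsilon_j=\rho^m$ with $\rho\in J$.

Claim 2 gives $\Gamma(v_k^{\rho^ms})\ge\gamma/2$. Applying Claim 1 $m$ times gives $\Gamma(v_k^s)\ge\gamma/2$. Letting $k\to\infty$, we get $\Gamma(v^s)\ge\gamma/2$. But $u^s\le v^s$, because $0$ maximizes $u-v$. This is a contradiction. ∎

## 3. Estimates for the viscous problem

This section uses (H1) but not (H2).

We use the following known properties of $X$, in which balls are intersected with $X$.

* **(X1)** The geodesic and Euclidean distances are equivalent. Also $|B(x,r)|\le Cr^n$ for all $r$, and $|B(x,r)|\ge r^n/C$ for $r\le1$.
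* **(X2)** $\int_{B(x,r)}|f-f_{B(x,r)}|\le Cr\int_{B(x,Cr)}|Df|$ for $r\le1$, where $f_B$ is the mean over $B$.
* **(X3)** The heat semigroup $P_t$ preserves constants. Put $\mathsf g=Ct^{-n/2}e^{-|x-y|^2/(Ct)}$. For some $\beta\in(0,1]$, whenever $|x-x'|\le\sqrt t\le1$, its kernel satisfies
$$0\le p_t(x,y)\le\mathsf g,\qquad|p_t(x,y)-p_t(x',y)|\le(|x-x'|/\sqrt t)^\beta\,\mathsf g.$$

The volume and Poincaré inequalities for polyhedra with our chain condition are in [EF, PSC]. They pass to fans by scaling and to compact networks through charts. Property (X3) then follows from Sturm's parabolic Harnack inequality [St]. The dilated sets $X/\varepsilon$, $\varepsilon\le1$, satisfy (X1)–(X3) with the same constants.

By standard variational theory, (1.1) is solvable in the energy class with weight $\omega^2$, where $\omega=e^{-|x-x_0|/\varepsilon}$. Let $u$ be a subsolution, $v$ a supersolution, and $w=(u-v)_+$. Testing with $\omega^2w$ gives
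$$\tfrac12\tfrac d{dt}\int\omega^2w^2+\varepsilon\int\omega^2|Dw|^2\le(2+\Lambda)\int\omega^2w|Dw|.$$
Hence
$$\|\omega w(t)\|_{L^2}\le e^{ct/\varepsilon}\|\omega w(0)\|_{L^2}. \tag{3.1}$$
This yields uniqueness, comparison and contraction in $L^\infty$.

For a compact set $Q\subset(0,\infty)\times X$, write
$$[f]_{\varepsilon,Q}=\sup_{\zeta\in Q}\ \varepsilon^{-n-1}\int_{B(\zeta,\varepsilon)}|f|,$$
where the balls are in space-time.

**Proposition 3.1.** *There are $L$ and $\alpha\in(0,1]$, depending only on $X$, $\Lambda$ and $\operatorname{Lip}u_0$, such that for $\varepsilon\le1$*
$$|u^\varepsilon(\zeta)-u^\varepsilon(\zeta')|\le L\big(|\zeta-\zeta'|+\varepsilon^{1-\alpha}|\zeta-\zeta'|^\alpha\big),\qquad\big[\,|Du^\varepsilon|^2+|u_t^\varepsilon|^2\big]_{\varepsilon,Q}\le L. \tag{3.2}$$
*The first bound holds on $[0,\infty)\times X$, and the second for $Q\subset\{t\ge3\varepsilon\}$.*

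*Proof.* By truncation and (3.1) we may assume that $u_0$ is bounded. The function $U(t,y)=u^\varepsilon(\varepsilon t,\varepsilon y)/\varepsilon$ is then bounded on finite time intervals. It solves $U_t-\Delta U+H(\varepsilon y,DU)=0$ on $X/\varepsilon$.

*(a) Comparison with the heat flow.* Suppose that $f=U(t)$ satisfies $|f(y)-f(y')|\le M(1+|y-y'|)$ with $M\ge1$. We claim that
$$|U(t+\tau)-P_\tau f|\le CM\sqrt\tau\qquad(\tau\le1). \tag{3.3}$$
For $\sigma>0$ we have $-\Lambda\le H\le\sigma|p|^2+c_\sigma$, where $c_\sigma=\Lambda+\Lambda^2/(4\sigma)$. So $U-\Lambda t$ and $e^{-\sigma(U+c_\sigma t)}$ are subsolutions of the heat equation, and
$$-\sigma^{-1}\log P_\tau e^{-\sigma f}-c_\sigma\tau\le U(t+\tau)\le P_\tau f+\Lambda\tau .$$
Take $\sigma=\sqrt\tau/M$, fix $y$, and let $Y=\sigma(f-P_\tau f(y))$. Then $P_\tau Y(y)=0$ and $|Y(y')|\le C\sqrt\tau(1+|y-y'|)$. The inequality $e^{-Y}\le1-Y+Y^2e^{|Y|}$ and (X3) give $P_\tau e^{-Y}(y)\le1+C\tau$. This proves (3.3).

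*(b) Time increments.* By (3.3) at $t=0$ and (X3), $\|U(\tau)-U(0)\|_\infty\le C\sqrt\tau$ for $\tau\le1$. By contraction,
$$\|U(t+\tau)-U(t)\|_\infty\le C(\sqrt\tau+\tau)\qquad(t,\tau\ge0). \tag{3.4}$$

*(c) Coercivity.* Fix $y_0$ and test the equation with $\omega_0=e^{-|y-y_0|/(2\Lambda)}$. Since $H+DU\cdot D\omega_0/\omega_0\ge|DU|/(2\Lambda)-\Lambda$, (3.4) gives
$$\int_{t-1}^t\!\int\omega_0|DU|\le C\qquad(t\ge1). \tag{3.5}$$

*(d) Oscillation.* Chaining (X2) gives, for any $f$,
$$\int_{B(y',1)}|f-f_{B(y_0,1)}|\le Ce^{C|y'-y_0|}\int\omega_0|Df|.$$
By the Gaussian bound it follows that $\operatorname{osc}_{B(y_0,1)}P_sf\le C_\tau\int\omega_0|Df|$ for $\tau\le s\le2\tau\le1$.

Let $M$ be the least constant allowed in (a) for all $t\le T$. It is finite. For $1\le t\le T$, compare $U(t)$ with $P_sU(t-s)$ using (3.3), average over $s\in[\tau,2\tau]$, and use (3.5). We obtain
$$\operatorname{osc}_{B(y_0,1)}U(t)\le CM\sqrt\tau+C_\tau .$$
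For $t\le1$ the oscillation is bounded by (3.4). Chaining now gives $M\le CM\sqrt\tau+C_\tau$. Fixing $\tau$ small bounds $M$ independently of $T$ and $\varepsilon$.

*(e) Conclusion.* Let $r=|y-y'|\le1$. If $t\ge r$, then (3.3) with $\tau=r$ and (X3) give $|U(t,y)-U(t,y')|\le Cr^{\beta/2}$. If $t<r$, this follows from (3.4). Together with (b) and (d), this is the first bound in (3.2).

For the second, use the local energy estimates obtained by testing with $\chi^2(U-\text{const})$ and then with $\chi^2U_t$, where $\chi$ is a cutoff. ∎

## 4. Proof of Theorem A

Call a Lipschitz function $u$ on $[0,\infty)\times X$ a *limit subsolution* if there are $L$, $\alpha$, $\varepsilon_j\to0$ and $u_j\in H^1_{\rm loc}$ with the following properties. On each compact $Q\subset(0,\infty)\times X$, the functions $u_j$ are defined for large $j$, converge uniformly to $u$, satisfy (3.2) with $\varepsilon=\varepsilon_j$, and satisfy weakly
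$$\partial_tu_j-\varepsilon_j\Delta u_j+H(x,Du_j)\le f_j+\varepsilon_j\operatorname{div}F_j,\qquad\big[\,|f_j|+|F_j|^2\big]_{\varepsilon_j,Q}\to0. \tag{4.1}$$
*Limit supersolutions* are defined by reversing the differential inequality.

**Lemma 4.1 (freezing).** *Read $u_j$ in a chart at $x$. On $\{|y|\le\delta\}$, for small $\delta$, it satisfies (3.2) with constant $CL$, where $C$ depends only on $X$. It also satisfies the differential inequality in (4.1) for the tangent problem, with new errors such that*
$$\big[\,|\tilde f_j|+|\tilde F_j|^2\big]\le C\big[\,|f_j|+|F_j|^2\big]+o_\delta(1),$$
*where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $j$.*

*Proof.* The chart is $2$-bi-Lipschitz near $x$, which gives (3.2). Changing variables in the weak form gives
$$\varrho\,\partial_tu_j-\varepsilon_j\operatorname{div}(\mathsf aDu_j)+\varrho H(\Psi^{-1}y,\mathsf mDu_j)\le\varrho f_j+\varepsilon_j\operatorname{div}F_j'.$$
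Here $|F'_j|\le C|F_j|$. As $y\to0$, the Jacobian $\varrho$ tends to $1$, and $\mathsf a,\mathsf m$ tend to the identity on each cell.

The additional errors are $(\mathsf a-\mathrm{Id})Du_j$ in $F_j$, and
$$(1-\varrho)\partial_tu_j+\big(H^x(y,Du_j)-\varrho H(\Psi^{-1}y,\mathsf mDu_j)\big)$$
in $f_j$. The terms containing $\mathsf a-\mathrm{Id}$ and $1-\varrho$ are $o_\delta(1)$ by (3.2). For fixed $k\ge1$, the last term is $o_\delta(1)$ where $|Du_j|\le k$, by (H2). Elsewhere it is at most $C|Du_j|^2/k$, by (H1). Since $k$ is arbitrary, the lemma follows. ∎

**Theorem 4.2 (comparison).** *If $u$ is a limit subsolution, $v$ is a limit supersolution and $u(0)\le v(0)$, then $u\le v$.*

*Proof.* Let $(u_j,\varepsilon_j)$ and $(v_k,\varepsilon_k')$ be the approximating sequences. Suppose that $u>v$ somewhere, and put
$$g(t,x)=\lambda(t+t^2)+\gamma|x|. \tag{4.2}$$
Fix $\lambda>0$ small. Since $u-v\le Ct$, for every small $\gamma>0$ the function $u-v-g$ has a positive maximum, at a point $(t_0,x_0)$ with $t_0>0$. Let $R\ge2$, to be chosen below, and take $\gamma\le\lambda/(8R)$.

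Work in a chart at $x_0$. Apply Theorem 2.1 to $u_j-g$ and $v_k$, with the cones $\mathbb R\times K_i$. We get an $(R+1,\lambda/4)$-contact at points $a,b$. Write $h=(\tau,y)$ and
$$U(h)=\frac{u_j(a+\varepsilon_jh)-u_j(a)}{\varepsilon_j},\qquad V(h)=\frac{v_k(b+\varepsilon_k'h)-v_k(b)}{\varepsilon_k'}.$$

By (C1), $U$ and $V$ are defined on the same cylinder $[-1,0]\times P$, where $P$ is a translate of $K$ intersected with $B_R$. They also see the same frozen Hamiltonian $\bar H$ there. By Lemma 4.1,
$$(U-V)_\tau-\Delta(U-V)+\bar H(y,DU)-\bar H(y,DV)\le f+\operatorname{div}F. \tag{4.3}$$
With $R$ and $\gamma$ fixed, the error $\mathcal E=\int_{-1}^0\int_P(|f|+|F|^2)$ can be made arbitrarily small. Indeed, $j,k$ can be taken arbitrarily large and $a,b$ arbitrarily close to $(t_0,0)$.

Since $g_t\ge\lambda$, (C2) gives $U-V\le\lambda\tau+\lambda/2$ on the cylinder. So $w=(U-V+\lambda/2)_+$ satisfies
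$$w(-1,\cdot)=0,\qquad0\le w\le\lambda,\qquad w(0,0)=\lambda/2 .$$

Test (4.3) with $\chi^2w$, where $\chi=(e^{-|y|}-e^{-R})_+$ and $|D\chi|\le\chi+e^{-R}$. Using (H1), Young's inequality and Gronwall's lemma, we get
$$\int_P\chi^2w(0,\cdot)^2\le CR^ne^{-2R}+C\mathcal E .$$
On the other hand, the Hölder bound in (3.2) gives $w(0,\cdot)\ge\lambda/4$ on a ball of fixed radius about $0$. The left side is therefore at least some $c_1>0$.

The constants $c_1$ and $C$ depend only on $\lambda,L,\alpha,\Lambda$ and $X$, because the volume bounds in (X1) pass uniformly to the tangent cones. Choosing first $R$ large and then $\mathcal E$ small gives a contradiction. ∎

**Parts 1 and 2 of Theorem A.** By Proposition 3.1, every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon$ converges locally uniformly. The limit has initial value $u_0$ and is both a limit subsolution and a limit supersolution. By Theorem 4.2 there is only one such function. This proves convergence. The same uniqueness, applied to $u(s+\cdot,\cdot)$, gives the semigroup law.

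Suppose $f\le g$ on $B(x_0,r)$ with $r>ct$. For the corresponding viscous solutions, the right side of (3.1) is $O(e^{(ct-r)/\varepsilon})$. Hence $S_tf\le S_tg$ near $x_0$. Since $S_t$ commutes with adding constants, (1.2) follows.

For part 3, fix a chart at $x$ and write $\mathcal R_hg(y)=h^{-1}g(\Psi^{-1}(hy))$.

**Lemma 4.3 (locality).** *Let $g_h$ be equi-Lipschitz on $X$. If $\mathcal R_hg_h\to G$ locally uniformly along a sequence $h\to0$, then $\mathcal R_hS_{ht}g_h\to S_t^xG$ locally uniformly in $(t,y)$.*

*Proof.* The functions $\mathcal R_hS_{ht}g_h$ are equi-Lipschitz. Let $U$ be a subsequential limit, so that $U(0)=G$.

Choose $\varepsilon(h)\le h^2$ such that the viscous solution with datum $g_h$ is within $h^2$ of $S_tg_h$ on $[0,1]\times B(x,1)$. The rescaled viscous solutions converge to $U$. By Proposition 3.1 and Lemma 4.1 with $\delta=O(h)$, they satisfy (3.2) and both versions of (4.1) for the tangent problem, at scale $\varepsilon(h)/h$. Theorem 4.2 gives $U(t)=S_t^xG$. ∎

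**Part 3 of Theorem A.** Apply Lemma 4.3 with $g_h=u(t+hs,\cdot)-u(t,x)$. This shows that the blow-ups of $u=S_tu_0$ have the stated property.

Conversely, let $u,v$ both have that property and the same initial value, and suppose that $u>v$ somewhere. Maximize $u-v-g$, with $g$ as in (4.2) and $\gamma<\lambda/c$. Blow up both functions at the maximum point along a common sequence. The limits satisfy $U(-1,y)-V(-1,y)\le-\lambda+\gamma|y|$. Then (1.2) gives $0=U(0,0)-V(0,0)\le-\lambda+c\gamma<0$, a contradiction. ∎

## 5. Proof of Theorem B

In this section $H$ is convex in $p$, and $u(t)=S_tu_0$.

**Lemma 5.1.** $S_t\min(f,g)=\min(S_tf,S_tg)$.

*Proof.* Monotonicity gives "$\le$". Let $u^\varepsilon,v^\varepsilon$ be the viscous solutions with data $f,g$, and set
$$w^\varepsilon=-\sqrt\varepsilon\,\log\big(e^{-u^\varepsilon/\sqrt\varepsilon}+e^{-v^\varepsilon/\sqrt\varepsilon}\big).$$
Its first derivatives are convex combinations of those of $u^\varepsilon$ and $v^\varepsilon$, with a weight $\vartheta$ such that $|D\vartheta|\le|Du^\varepsilon-Dv^\varepsilon|/\sqrt\varepsilon$. By convexity,
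$$w_t^\varepsilon-\varepsilon\Delta w^\varepsilon+H(x,Dw^\varepsilon)\le\sqrt\varepsilon\,|Du^\varepsilon-Dv^\varepsilon|^2 .$$
By (3.2), the limit $\min(S_tf,S_tg)$ of $w^\varepsilon$ is a limit subsolution. Theorem 4.2 gives "$\ge$". ∎

**Lemma 5.2.** *For each $(t,x)$ there is a $c$-Lipschitz curve $\xi:[0,t]\to X$ with $\xi(t)=x$ such that, for all $s<s'$ and all Lipschitz $g$,*
$$S_{s'-s}g(\xi(s'))-g(\xi(s))\le u(s',\xi(s'))-u(s,\xi(s)). \tag{5.1}$$

*Proof.* Let $\tau>0$, let $f$ be Lipschitz, and let $k\ge\operatorname{Lip}f$. On $B(x,c\tau)$, $f$ is a uniform limit of finite minima of the functions $f(y)+k|\cdot-y|$ with $y\in B(x,c\tau)$. By Lemma 5.1 and (1.2),
$$S_\tau f(x)=\min_{y\in B(x,c\tau)}\big[f(y)+S_\tau(k|\cdot-y|)(x)\big].$$
Let $y_k$ be a minimizer. If $\operatorname{Lip}g\le k$, then $g\le g(y_k)+k|\cdot-y_k|$, so
$$S_\tau g(x)-g(y_k)\le S_\tau f(x)-f(y_k).$$
A limit point of $(y_k)$ satisfies this inequality for every Lipschitz $g$.

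Now take $\tau=t/m$ and $x_m=x$. Going backwards, choose $x_i$ from $x_{i+1}$ in this way, with $f=u(i\tau)$. Then $|x_{i+1}-x_i|\le c\tau$. Apply the one-step inequalities to $g,S_\tau g,S_{2\tau}g,\dots$ and add them. This gives (5.1) for the discrete curve. Let $m\to\infty$ along a subsequence. ∎

**Lemma 5.3.** *For $q\in E_x$,*
$$\mathcal L(x,q)=\sup\{S_1^xG(q)-G(0):\ G\text{ Lipschitz on }K^x\}.$$

*Proof of "$\le$".* Let $p\in E_x$, and let $w$ be admissible with $-\Delta w+H^x(y,p+Dw)\le\lambda$. Then $p\cdot y+\varepsilon w(y/\varepsilon)-\lambda t$ is a viscous subsolution. It satisfies (3.2), the energy bound being Caccioppoli's inequality.

Along a subsequence it converges to $G-\lambda t$, where $G$ is Lipschitz and $G(y)=p\cdot y$ on $E_x$. Theorem 4.2 gives $S_1^xG(q)-G(0)\ge p\cdot q-\lambda$. Take the supremum over $p$ and $\lambda$.

*Proof of "$\ge$".* Write $K^x=E_x\times K'$, with coordinates $(z,y)$. Let $U(t)=S_t^xG$, and let $U^\varepsilon$ be its viscous approximations. Take $0\le\chi\in C_c^\infty((0,\infty)\times E_x)$ with integral $1$, and set
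$$w^\varepsilon(y)=\varepsilon^{-1}\int\chi(t,z)\big[U^\varepsilon(t,z,\varepsilon y)-U^\varepsilon(t,z,0)\big]\,dt\,dz .$$
Average the equation against $\chi$ and use Jensen's inequality. This gives
$$-\Delta w^\varepsilon+H^x(y,p^\varepsilon(y)+Dw^\varepsilon)\le\lambda^\varepsilon(y),$$
where
$$p^\varepsilon(y)=-\int D_z\chi\;U^\varepsilon(t,z,\varepsilon y),\qquad\lambda^\varepsilon(y)=\int(\chi_t+\varepsilon\Delta_z\chi)\,U^\varepsilon(t,z,\varepsilon y).$$
These converge locally uniformly to the constants $p=\int\chi\,D_zU(t,z,0)$ and $\lambda=-\int\chi\,U_t(t,z,0)$.

By (3.2), a subsequence of $w^\varepsilon$ converges to an admissible $w$, locally uniformly and weakly in $H^1_{\rm loc}$. The inequality passes to the limit by convexity. So $A_x(p)\le\lambda$, and
$$\int\chi\,(U_t+q\cdot D_zU)(t,z,0)=p\cdot q-\lambda\le\mathcal L(x,q).$$
Since $\chi$ is arbitrary and $U$ is Lipschitz, $U(1,q,0)-U(0,0,0)\le\mathcal L(x,q)$. ∎

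**Conclusion.** Let $\xi$ be absolutely continuous. We first note that $\dot\xi(s)\in E_{\xi(s)}$ for a.e. $s$. Indeed, $X$ is covered by countably many $C^1$ manifolds $\Sigma$, the preimages under charts of relatively open faces. They satisfy $T_x\Sigma\subset E_x$, and $\dot\xi$ is tangent to $\Sigma$ a.e. on $\xi^{-1}(\Sigma)$.

Fix such an $s$ at which $\ell(s)=\frac d{ds}u(s,\xi(s))$ also exists. Put $x=\xi(s)$ and $q=\dot\xi(s)$. Since $\Psi(\xi(s+h))/h\to q$, Lemma 4.3 gives
$$h^{-1}\big[S_hg_h(\xi(s+h))-g_h(x)\big]\to S_1^xG(q)-G(0) \tag{5.2}$$
whenever the $g_h$ are equi-Lipschitz and $\mathcal R_hg_h\to G$.

Any Lipschitz $G$ on $\mathbb R^N$ arises in this way, from $g_h=hG((\cdot-x)/h)$. For this choice the left side of (5.2) is continuous in $s$. By (1.2), a fixed countable set of functions $G$ suffices in Lemma 5.3. Hence $\mathcal L(\xi,\dot\xi)$ is measurable.

Now take $g_h=u(s,\cdot)-u(s,x)$ and pass to a subsequence. Then (5.2) and Lemma 5.3 give $\ell(s)\le\mathcal L(x,q)$. Integrating, we find for every curve that
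$$u(t,\xi(t))\le u_0(\xi(0))+\int_0^t\mathcal L(\xi,\dot\xi)\,ds.$$

For the curve of Lemma 5.2, (5.1) and (5.2) give $S_1^xG(q)-G(0)\le\ell(s)$ for every $G$. So $\mathcal L(\xi,\dot\xi)\le\ell$ a.e., and equality holds for this curve. ∎

## 6. Proofs of Theorems C and D

**Proof of Theorem C.** Let $\pi_k$ be the projection onto $B_k$, and put $H_k(x,p)=H(x,\pi_kp)+(|p|-k)_+$. If $H$ is convex, use instead $H_k(x,p)=\inf_{p'}[H(x,p')+k|p-p'|]$.

In both cases $H_k$ satisfies (H1), with a constant depending on $k$, and (H2). It obeys $|p|/\Lambda-\Lambda\le H_k\le2\Lambda(1+|p|^2)$, and it equals $H$ on any given ball when $k$ is large. So it suffices to bound the gradient of the solution for $H_k$, independently of $k$ and $\varepsilon$.

Rescale that solution to $U$ as in Section 3. Comparison with $U(0)\pm Ct$ and contraction give $|U_t|\le C$. At almost every fixed time, $U$ is bounded, lies in $W^{2,r}_{\rm loc}$ for all $r<\infty$, and satisfies
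$$|DU|/\Lambda-C\le\Delta U\le2\Lambda|DU|^2+C .$$
As in (3.5), $\int_{B(y,1)}|DU|\le C$. Let $\bar U(y)$ be the mean of $U$ on $B(y,1)$. Then $|D\bar U|\le C$ and $\int_{B(y,1)}|U-\bar U|\le C$. Also $U\le\bar U+C$, because $\Delta U\ge-C$.

For a lower bound, let $\delta<1$ and choose $y_0$ where $U-\bar U$ is within $\delta$ of its infimum. Then $W=U-U(y_0)+C\delta\ge0$ on $B(y_0,\delta)$. There $Z=1-e^{-2\Lambda W}$ satisfies $Z\ge0$, $\Delta Z\le C$ and $Z(y_0)\le C\delta$. Its mean over the ball is therefore at most $C\delta$.

For a small fixed $\delta$ it follows that $W\le1$ on half of the ball. On that set $U-\bar U\le\inf(U-\bar U)+C$. The integral bound now gives $\inf(U-\bar U)\ge-C$.

Thus $U$ has bounded oscillation on unit balls, and $|\Delta U|\le C(1+|DU|^2)$. The interior estimate of Ladyzhenskaya and Ural'tseva [LU, Ch. 4] bounds $|DU|$ in terms of these two constants. ∎

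**Proof of Theorem D.** For $\nu=0$ the solutions are equi-Lipschitz, by coercivity. For $\nu>0$, Proposition 3.1 applies, since it uses only (H1). Interior parabolic estimates at scale $\varepsilon$ then bound $Du^\varepsilon$ for $t\ge\varepsilon$.

Let $u,v$ be limits along sequences $\varepsilon_j$ and $\varepsilon_k'$, and suppose that $u>v$ somewhere. Take $g$ as in (4.2), with $\lambda$ small and fixed, $\gamma=R^{-2}$, and $R$ large. Then $u-v-g$ has a maximum at a positive time.

Let the cones be the products of $\mathbb R$ with the closed orthants of $\mathbb R^n$, and let $\Theta=[0,1)^n$. With coordinatewise integer parts, apply Theorem 2.1 to
$$u^{\varepsilon_j}\big(t,\varepsilon_j(\lfloor x/\varepsilon_j\rfloor+\theta)\big)-g(t,x)\qquad\text{and}\qquad u^{\varepsilon_k'}\big(t,\varepsilon_k'(\lfloor x/\varepsilon_k'\rfloor+\theta)\big).$$
We get an $(R,1/R)$-contact at points $(t_a,a)$ and $(t_b,b)$, with parameter $\theta$. We may assume that $t_a/\varepsilon_j$ and $t_b/\varepsilon'_k$ exceed $2R$.

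Put $\bar a=\lfloor a/\varepsilon_j\rfloor+\theta$ and $\bar b=\lfloor b/\varepsilon'_k\rfloor+\theta$, so that $\bar a-\bar b\in\mathbb Z^n$. By (C1), for each $i$, either $\bar a_i=\bar b_i$, or both have the same sign and modulus at least $R-1$. Applying (1.3) one coordinate at a time gives
$$H(\bar a+y,p)-H(\bar b+y,p)\to0\quad\text{locally uniformly as }R\to\infty .$$

Define
$$U_R(\tau,y)=\varepsilon_j^{-1}\big[u^{\varepsilon_j}(t_a+\varepsilon_j\tau,\varepsilon_j(\bar a+y))-u^{\varepsilon_j}(t_a,\varepsilon_j\bar a)\big],$$
and define $V_R$ in the same way from $\varepsilon_k',t_b,\bar b$. Every $y$ can be written as $h+\theta'-\theta$ with $h\in\mathbb Z^n$ and $\theta'\in\Theta$. So (C2) gives $U_R-V_R\le\lambda\tau+2/R$ on any fixed compact subset of $\{\tau\le0\}$, once $R$ is large.

Let $R\to\infty$ along a subsequence. The two translated Hamiltonians converge to the same $H_\infty$. The functions $U_R,V_R$ converge to solutions $U,V$, Lipschitz in space, of the same equation
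$$W_\tau+H_\infty(y,DW)=\nu\Delta W.$$
They satisfy $U(-1,\cdot)\le V(-1,\cdot)-\lambda$ and $U(0,0)=V(0,0)=0$. This contradicts the comparison principle for that equation, which is classical for $\nu=0$ and follows from (3.1) for $\nu>0$.

Hence $u\le v$, and by symmetry $u=v$. ∎

## References

[AL1] Y. Achdou, C. Le Bris, Homogenization of some periodic Hamilton–Jacobi equations with defects, *Comm. PDE* 48 (2023).

[AL2] Y. Achdou, C. Le Bris, Homogenization of Hamilton–Jacobi equations with defects leading to stratified problems, arXiv:2412.07280.

[BBCI] G. Barles, A. Briani, E. Chasseigne, C. Imbert, Flux-limited and classical viscosity solutions for regional control problems, arXiv:1611.01977.

[BC] G. Barles, E. Chasseigne, *On Modern Approaches of Hamilton–Jacobi Equations and Control Problems with Discontinuities*, Birkhäuser, 2024.

[BDE] M. Boué, P. Dupuis, R. S. Ellis, Large deviations for small noise diffusions with discontinuous statistics, *Probab. Theory Related Fields* 116 (2000).

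[BH] A. Bressan, Y. Hong, Optimal control problems on stratified domains, *Netw. Heterog. Media* 2 (2007).

[Br] A. Bressan, The unique limit of the Glimm scheme, *Arch. Rational Mech. Anal.* 130 (1995).

[CH] X. Chen, B. Hu, Viscosity solutions of discontinuous Hamilton–Jacobi equations, *Interfaces Free Bound.* 10 (2008).

[CMS] F. Camilli, C. Marchi, D. Schieborn, The vanishing viscosity limit for Hamilton–Jacobi equations on networks, *J. Differential Equations* 254 (2013).

[DE] P. Dupuis, R. S. Ellis, The large deviation principle for a general class of queueing systems I, *Trans. AMS* 347 (1995).

[EF] J. Eells, B. Fuglede, *Harmonic Maps between Riemannian Polyhedra*, Cambridge University Press, 2001.

[FIM] N. Forcadel, C. Imbert, R. Monneau, The twin blow-up method for Hamilton–Jacobi equations in higher dimension, arXiv:2401.07741.

[Ig] I. Ignatiouk-Robert, Large deviations for processes with discontinuous statistics, *Ann. Probab.* 33 (2005).

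[IM] C. Imbert, R. Monneau, Flux-limited solutions for quasi-convex Hamilton–Jacobi equations on networks, *Ann. Sci. ENS* 50 (2017); the multi-dimensional case, arXiv:1410.3056.

[IN] C. Imbert, V. D. Nguyen, Effective junction conditions for degenerate parabolic equations, arXiv:1601.01862.

[LS] P.-L. Lions, P. Souganidis, Well posedness for multi-dimensional junction problems with Kirchoff-type conditions, arXiv:1704.04001.

[LU] O. Ladyzhenskaya, N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.

[Mo] P. Morfe, Convergence & rates for Hamilton–Jacobi equations with Kirchoff junction conditions, *NoDEA* 27 (2020).

[Po] M. Pozza, Lax–Oleinik formula for nonautonomous Hamilton–Jacobi equations on networks, arXiv:2605.13704.

[PS] M. Pozza, A. Siconolfi, Lax–Oleinik formula on networks, *SIAM J. Math. Anal.* 55 (2023).

[PSC] M. Pivarski, L. Saloff-Coste, Small time heat kernel behavior on Riemannian complexes, *New York J. Math.* 14 (2008); see also M. Pivarski, arXiv:0801.3038.

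[St] K.-T. Sturm, Analysis on local Dirichlet spaces III: the parabolic Harnack inequality, *J. Math. Pures Appl.* 75 (1996).
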